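\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Symmetric products of curves of large genus]
{Symmetric products of curves of large genus and their cones of effective divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a very general curve $C$ of genus $g$, the pseudoeffective cone of the
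symmetric product $C_d$ is spanned by the diagonal and by a class
$\theta-c(g,d)\,x$. We determine this second ray asymptotically: as
$g/d\to\infty$, we have $g-c(g,d)\sim\xi_d\sqrt g$, uniformly in $d\geq 2$,
where $\xi_d$ is the largest zero of the $d$-th Hermite polynomial.
We also prove that, on every curve and for every $d\leq g$, the class
$\theta-cx$ is big for all $c\geq0$ up to the first zero of its top
self-intersection. In particular, $c(g,d)\geq(\sqrt g-\sqrt{d-1})^2$.
\end{abstract}

\maketitle

\section*{Introduction}

The $d$-th symmetric product $C_d$ of a smooth complex projective curve $C$ of
genus $g$ carries two natural divisor classes: the class $x$ of the divisors
that contain a fixed point, and the pull-back $\theta$ of the principal
polarization of the Jacobian. When $C$ is very general, they span the
N\'eron--Severi space. The pseudoeffective cone of $C_d$ then has just two
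boundary rays, and finding them is a long-standing problem (see
\cite[\S1.5.B]{Laz} for $d=2$, and \cite{BKLV} for an overview).

Kouvidakis \cite{Kou} showed that the diagonal spans one of the rays. For
$2\leq d\leq g$, the other one is described by the \emph{slope}
\[
c(C,d):=\sup\{c\,|\,\theta-cx\ \text{is pseudoeffective}\}.
\]
We write $c(g,d)$ for its value on a very general curve of genus $g$.

This number has been understood near the two ends of the range.
Mustopa computed it for $d=g-1$ and $d=g-2$, where it is close to $1$
(\cite{Mus1}, \cite{Mus2}). For $d=2$, Kouvidakis proved that
$c(g,2)=g-\sqrt g$ when $g$ is a perfect square. Ciliberto and Kouvidakis
\cite{CK} derived the same formula for all $g\geq10$ from Nagata's conjecture,
and further results in this direction are due to Ross \cite{Ross}. The related
problem of the nef cone has been studied by Pacienza \cite{Pac} and, for
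cartesian products, by Fulger and Murayama \cite{FM}.

In between, much less is known. The divisors subordinate to a linear series of
dimension $d-1$ give $c(g,d)\geq\lfloor g/d\rfloor$, and the divisors that Mustopa
obtains from kernel bundles have slope $g/d$. Pulling divisors back from
$C\times C$ gives $c(g,d)\geq g-(d-1)\sqrt g$, which is useful only when
$d<\sqrt g+1$. In the opposite direction, $c(g,d)$ is at most $g-d+1$ and at
most $c(g,2)$. Thus, for $d=g/2$, these bounds locate the slope between $2$ and
$g/2+1$. For fixed $d\geq3$, they locate $g-c(g,d)$ between about $\sqrt g$ and
$(d-1)\sqrt g$. To our knowledge, neither the order of magnitude in the first
case nor the constant in the second case has been found.

\medskip

In this paper we determine both. Let $H_d$ be the monic Hermite polynomials,
defined by $H_0=1$, $H_1=y$ and $H_{k+1}=yH_k-kH_{k-1}$, and call $\xi_d$ the
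largest zero of $H_d$. So $\xi_2=1$, $\xi_3=\sqrt3$, $\xi_4=\sqrt{3+\sqrt6}$
and $\xi_d\sim2\sqrt d$. The main result is the following.

\begin{theoremA}
As $g/d\to\infty$, uniformly in $d\geq2$,
\[
c(g,d)=g-(1+o(1))\,\xi_d\sqrt g .
\]
In particular, $g-c(g,d)\sim2\sqrt{gd}$ if $d\to\infty$ and $d=o(g)$.
\end{theoremA}

One half of Theorem~A is an existence statement for divisors, which is not
asymptotic and holds on every curve. The top self-intersection
$(\theta-cx)^d$ is a Laguerre polynomial in $c$; call $\lambda_{g,d}$ its
smallest zero.

\begin{theoremB}
Let $C$ be any smooth curve of genus $g$ and let $2\leq d\leq g$. Then
\[
\vol_{C_d}(\theta-cx)\geq(\theta-cx)^d>0
\qquad\text{for all }\ 0\leq c<\lambda_{g,d}.
\]
Consequently,
\[
c(C,d)\geq\lambda_{g,d}\geq
\max\Big\{\big(\sqrt g-\sqrt{d-1}\big)^2,\ g-\xi_d\sqrt g-(d-1)\Big\}.
\]
\end{theoremB}

For instance, the slope is at least $0.085\,g$ when $d=g/2$. Notice that the
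classes in Theorem~B need not be nef: as soon as $C$ has a pencil of degree $d$,
none of them is, except for $\theta$ itself.

Without any assumption on the ratio $g/d$, we obtain the order of magnitude of
$g-c(g,d)$.

\begin{theoremC}
For all $2\leq d\leq g$,
\[
\tfrac12\sqrt{g(d-1)}\leq(d-1)\Big\lfloor\sqrt{\tfrac{g}{d-1}}\Big\rfloor
\leq g-c(g,d)\leq2\sqrt{g(d-1)}-(d-1).
\]
\end{theoremC}

\begin{remark*}
We do not compute $c(g,d)$ exactly. When $d/g$ tends to a limit
$\alpha\in(0,1)$, Theorem~B shows that the slope grows linearly in $g$, but we
do not know whether $c(g,d)/g$ tends to our lower bound $(1-\sqrt\alpha)^2$.
\end{remark*}

The proof of Theorem~B does not exhibit any divisor. We show that the volumes
of $\theta-cx$ on $C_{d-1}$, $C_d$ and $C_{d+1}$ satisfy the three-term
recurrence of the intersection numbers, with an inequality in place of the
equality. The tools are Fujita approximation and the orthogonality estimate of
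Boucksom, Demailly, P\u{a}un and Peternell \cite{BDPP}. The induction on ratios
that follows is of the kind used for the Lov\'asz local lemma by Shearer
\cite{She}, and for its quantum version by Ambainis, Kempe and Sattath
\cite{AKS}.

For the upper bound on the slope, we degenerate $C$ to a nodal curve with
rational components, as Ciliberto and Kouvidakis did for $d=2$. The new feature
is the shape of the degenerate curve. It has many components, and it forces the
points to lie on different ones, so that different pairs of points are subject
to independent vanishing conditions. The resulting interpolation problem is
solved by repeatedly splitting one variable, in the spirit of Dumnicki's cutting
method \cite{Dum}. The pattern of the splittings is Godsil's recursion for
matching polynomials \cite{God}. We adapt it from the proof by He, Li, Sun and
Zhang \cite{HLSZ} that Shearer's bound is tight for the quantum local lemma.

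\subsection*{Plan of the paper}
Section~\ref{sec:prelim} fixes the notation and recalls what we need about
volumes. In Section~\ref{sec:adding}, we establish the recursive inequality and
prove Theorem~B. Section~\ref{sec:poly} is independent of the previous ones and
treats the interpolation problem. In Section~\ref{sec:cone}, we specialize
divisors to nodal curves and deduce Theorems~A and~C.
Appendix~\ref{app} contains the facts about Hermite and Laguerre polynomials
that are used along the way.

\section{Divisors on symmetric products}\label{sec:prelim}

\subsection{The classes $x$ and $\theta$}
Let $C$ be a smooth complex projective curve of genus $g\geq2$ and let
$\pi:C^d\to C_d$ be the quotient map. On $C^d$, call $f_i$ the class of a fibre
of the $i$-th projection and $\delta_{ij}$ the class of the diagonal
$\Delta_{ij}=\{z_i=z_j\}$. The class
\[
p_{ij}:=f_i+f_j-\delta_{ij}
\]
is pulled back from the K\"unneth component $H^1(C)\otimes H^1(C)$ of
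$H^2(C\times C)$.

The following formulae can be found in \cite[Chapters VII--VIII]{ACGH}. The class
$x$ is ample, and $\theta^kx^{d-k}=g!/(g-k)!$ for $0\leq k\leq d\leq g$.
Moreover, $\pi^*x=\sum_if_i$ and
$\pi^*\theta=(g+d-1)\sum_if_i-\sum_{i<j}\delta_{ij}$. Hence
\begin{equation}\label{eq:L}
L_d:=\pi^*(\theta-cx)=(g-c)\sum_if_i+\sum_{i<j}p_{ij}.
\end{equation}
Finally, on $C^d\times C$ we have
\begin{equation}\label{eq:psquare}
\Big(\sum_{i=1}^dp_{i,d+1}\Big)^2=-2\,\pi^*\theta\cdot f_{d+1}.
\end{equation}

\subsection{Volumes}
The volume of a divisor $L$ on an irreducible projective variety of dimension
$n$ is $\vol(L)=\limsup_m n!\,h^0(mL)/m^n$. It depends only on the numerical
class, it extends continuously to real classes, and it is positive exactly on
big classes. It does not decrease when an effective class is added, and it gets
multiplied by the degree under a generically finite pull-back. We refer to
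\cite[\S2.2]{Laz}.

We will use Fujita's approximation theorem together with the orthogonality
estimate of \cite{BDPP}, in the following form.

\begin{theorem}[{\cite[Theorems 11.4.4 and 11.4.21]{Laz}}]\label{thm:fujita}
Let $L$ be a big rational class on a smooth projective variety $X$ of dimension
$n$, and let $\e>0$. There exist a birational morphism $\mu:Y\to X$, with $Y$
smooth and projective, and a numerical decomposition $\mu^*L=A+E$ into an ample
$\Q$-divisor $A$ and an effective $\Q$-divisor $E$, such that
\[
\vol(L)-\e\leq A^n\leq\vol(L)\qquad\text{and}\qquad A^{n-1}\cdot E\leq\e .
\]
\end{theorem}

\subsection{The slope of a very general curve}
Let $d\geq2$. It is convenient to set
\[
\nu(C,d):=g+d-1-c(C,d).
\]
This is the least $N$ for which $N\sum_if_i-\sum_{i<j}\delta_{ij}$ is
pseudoeffective on $C^d$. Because $\sum_if_i$ is ample, that class is big for
every $N>\nu(C,d)$. Intersecting with a moving copy of $C$, we see that
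$\nu(C,d)\geq d-1$.

\begin{lemma}\label{lemma:general}
The function $C\mapsto\nu(C,d)$ on $\mathcal M_g$ has a maximum $\nu(g,d)$,
which is attained by every very general curve. In particular,
$\nu(g,d)=g+d-1-c(g,d)$.
\end{lemma}

\begin{proof}
For positive integers $l,m$, let $Z_{l,m}\subset\mathcal M_g$ be the locus of
curves such that $(K_C^{l})^{\boxtimes d}(-m\sum_{i<j}\Delta_{ij})$ has a nonzero
section. It is closed by semicontinuity, and
\[
\nu(C,d)=\inf\{l(2g-2)/m\,|\,C\in Z_{l,m}\}.
\]
Suppose that $C$ avoids the countably many $Z_{l,m}$ that are proper subsets.
Then every $Z_{l,m}$ that contains $C$ contains every other curve $C'$, and so
$\nu(C',d)\leq\nu(C,d)$.
\end{proof}

\section{Adding a point}\label{sec:adding}

\subsection{A recursive inequality}
Fix the curve $C$ and a rational number $0\leq c<g$. Set $v_0=1$ and
\[
v_d:=\vol_{C_d}(\theta-cx)=\frac{1}{d!}\vol_{C^d}(L_d),
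\]
so that $v_1=g-c$.

\begin{proposition}\label{prop:recursion}
If $d\geq1$ and $v_d>0$, then
\[
v_{d+1}\geq(g-c-d)\,v_d-cd\,v_{d-1}.
\]
\end{proposition}

\begin{remark}
As a check, take $d=1$. The right hand side is $(g-c)^2-g$, which is the
self-intersection of $\theta-cx$ on the surface $C_2$. So in this case the
statement is the usual consequence of Riemann--Roch.
\end{remark}

\begin{proof}
Apply Theorem~\ref{thm:fujita} to $L_d$, and let $\mu:Y\to C^d$ and
$\mu^*L_d=A+E$ be the result. On $Y\times C$, call $f$ the class of
$Y\times\{\mathrm{pt}\}$ and $p$ the pull-back of $\sum_ip_{i,d+1}$. Define
\[
M:=A+(g-c)f+p .
\]
By \eqref{eq:L}, the pull-back of $L_{d+1}$ to $Y\times C$ is $M+E\times C$.
Hence $\vol(L_{d+1})\geq\vol(M)$.

Both $f$ and $p$ are numerically trivial on the fibres of $Y\times C\to C$. So
$M$ is ample on these fibres, and the higher direct images of $mM$ on $C$ vanish
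for $m$ large and divisible. As the base is a curve, the Leray spectral sequence
gives $H^i(mM)=0$ for $i\geq2$. Thus $h^0(mM)\geq\chi(mM)$, and
\[
(d+1)!\,v_{d+1}\geq\vol(M)\geq M^{d+1}.
\]

Because $p\in H^1(Y)\otimes H^1(C)$, the products $p\cdot f$, $p^3$ and
$A^d\cdot p$ vanish. Using \eqref{eq:psquare}, we get
\[
M^{d+1}=(d+1)\big[(g-c)A^d-d\,A^{d-1}\cdot\mu^*\pi^*\theta\big],
\]
where the intersections on the right are taken on $Y$. Now substitute
$\mu^*\pi^*\theta=A+E+c\sum_i\mu^*f_i$ to obtain
\begin{equation}\label{eq:M}
d!\,v_{d+1}\geq(g-c-d)A^d-d\,A^{d-1}\cdot E
-cd\sum_{i=1}^dA^{d-1}\cdot\mu^*f_i .
\end{equation}

To bound the last sum, let $F\cong C^{d-1}$ be a general fibre of the $i$-th
projection of $C^d$. Its preimage $F'\subset Y$ is irreducible, birational to
$F$ and not contained in the support of $E$. By \eqref{eq:L}, the restriction of
$L_d$ to $F$ is $L_{d-1}$. Hence
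\[
A^{d-1}\cdot\mu^*f_i=\vol(A|_{F'})\leq\vol\big((A+E)|_{F'}\big)
=(d-1)!\,v_{d-1}.
\]
(For $d=1$, both sides are equal to $1$.) So the sum in \eqref{eq:M} is at most
$d!\,v_{d-1}$. As $\e\to0$, we have $A^d\to d!\,v_d$ and $A^{d-1}\cdot E\to0$,
and the claim follows.
\end{proof}

\subsection{Proof of Theorem B}
Call $P_k=P_k(c)$ the top self-intersection of $\theta-cx$ on $C_k$. By
continuity of the volume, we may assume that $c\in[0,\lambda_{g,d})$ is
rational. According to Lemma~\ref{lemma:laguerre}, we have $c<g$, the numbers
$P_0,\dots,P_d$ are positive and
\[
P_{k+1}=(g-c-k)P_k-ckP_{k-1}.
\]
We claim that $v_k/v_{k-1}\geq P_k/P_{k-1}>0$ for $1\leq k\leq d$. For $k=1$,
both ratios are $g-c$. If the claim holds up to some $k<d$, then $v_k>0$ and
Proposition~\ref{prop:recursion} gives
\[
\frac{v_{k+1}}{v_k}\geq g-c-k-ck\,\frac{v_{k-1}}{v_k}
\geq g-c-k-ck\,\frac{P_{k-1}}{P_k}=\frac{P_{k+1}}{P_k}.
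\]
Multiplying these inequalities, we find $v_d\geq P_d>0$. The two lower bounds
on $\lambda_{g,d}$ are proved in Lemma~\ref{lemma:zero}. \qed

\section{Polynomials with prescribed vanishing}\label{sec:poly}

\subsection{Excluded weighted graphs}
Fix an integer $r\geq1$. Let $G$ be a finite simple graph, and attach a variable
$z_i$ and a real \emph{weight} $n_i$ to each vertex $i$. A \emph{configuration}
$S$ assigns $r$ points of the $(z_i,z_j)$-plane to each edge $ij$. A polynomial
in the $z_i$'s \emph{has order $m$ along $S$} if it belongs to the ideal
$(z_i-a,z_j-b)^m$, for every edge $ij$ and every point $(a,b)$ assigned to it.
Equivalently, it has multiplicity at least $m$ along the linear subspace
$\{z_i=a,\ z_j=b\}$.

\begin{definition}
The weighted graph $(G,n)$ is \emph{$r$-excluded} if, for every $m\geq1$, there
is a configuration $S$ such that no nonzero polynomial $F$ with
$\deg_{z_i}F\leq mn_i$ for all $i$ has order $m$ along $S$.
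\end{definition}

For a given $m$, the condition on $S$ is the injectivity of a matrix whose
entries are polynomials in the coordinates of $S$, so it is Zariski open.
Hence, if $(G,n)$ is $r$-excluded, a very general configuration works for all
$m$ at once.

Three properties are immediate. A graph with a negative weight is
$r$-excluded. Being $r$-excluded is preserved when the weights are decreased.
Finally, a graph that contains an $r$-excluded weighted subgraph is
$r$-excluded, as one sees by giving general values to the remaining variables.

\begin{lemma}\label{lemma:edge}
A single edge with weights $n_1,n_2\geq0$ is $r$-excluded if
$2(n_1+1)(n_2+1)\leq r$.
\end{lemma}

\begin{proof}
Let $a=\lfloor n_1\rfloor+1$ and $b=\lfloor n_2\rfloor+1$. Two general curves of
bidegree $(a,b)$ in $\PP^1\times\PP^1$ meet in $2ab\leq r$ distinct points of
$\C^2$. Choose a configuration that contains them, and suppose that $F\neq0$
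satisfies the degree bounds and has order $m$ along it. A general member of the
pencil spanned by the two curves has no component in common with $\{F=0\}$. By
B\'ezout's theorem,
\[
2ab\,m\leq b\,mn_1+a\,mn_2<2ab\,m,
\]
which is absurd.
\end{proof}

\subsection{Splitting a vertex}
Let $v$ be a vertex of $G$, and divide the edges at $v$ into two groups. Call
$G'$ (resp.\ $G''$) the graph obtained from $G$ by keeping only the first
(resp.\ second) group at $v$. The edges that do not contain $v$ belong to both
graphs, and the weights of the vertices other than $v$ are the same in $G$,
$G'$ and $G''$.

\begin{lemma}\label{lemma:split}
Suppose that $G'$ is $r$-excluded when $v$ has weight $n'$, and that $G''$ is
$r$-excluded when $v$ has weight $n''$. Then $G$ is $r$-excluded when $v$ has
weight $n'+n''$.
\end{lemma}

\begin{proof}
Fix $m$ and a general configuration $S$ for $G$. Its restrictions $S'$ and $S''$
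witness the two hypotheses for this $m$, and all its coordinates are nonzero.
Let $S(t)$ be obtained from $S$ by multiplying by $t$ the $z_v$-coordinates of
the points in the first group.

Suppose that, for every $t\in\C$, some nonzero polynomial satisfies the degree
bounds for $G$ and has order $m$ along $S(t)$. Then this linear system has a
nonzero solution over $\C(t)$. Clearing denominators, we obtain a solution
\[
F=\sum_kF_k\,z_v^k,
\]
which is not divisible by $t$, where each $F_k$ is a polynomial in $t$ and in the
variables other than $z_v$. Let $k_0$ be the least $k$ such that $F_k$ is not
divisible by $t$.

Assume first that $k_0>mn'$. The polynomial $F|_{t=0}$ has order $m$ along
$S''$. None of the subspaces defined by $S''$ lies in $\{z_v=0\}$, so the same
is true of $z_v^{-k_0}F|_{t=0}$. This nonzero polynomial has degree at most
$m(n'+n'')-k_0<mn''$ in $z_v$, against the hypothesis on $G''$.

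Assume now that $k_0\leq mn'$. The polynomial $\sum_kt^kF_k\,z_v^k$ has order
$m$ along $S'$ for all $t\neq0$, and so does each of its coefficients as a
polynomial in $t$. Let $t^eH$ be its lowest nonzero term. Looking at the
coefficient of $z_v^{k_0}$, we see that $e\leq k_0$. Moreover, the coefficient of
$z_v^k$ is divisible by $t^k$, so that $\deg_{z_v}H\leq e\leq mn'$. This
contradicts the hypothesis on $G'$.
\end{proof}

\subsection{The complete graph}
We say that a graph with weights $(y_i)$ is \emph{eventually excluded} if it is
$r$-excluded with the weights $(y_i\sqrt{r/2})$ for all large $r$. By
Lemma~\ref{lemma:edge}, an edge with weights $y_1,y_2\geq0$ is eventually
excluded if $y_1y_2<1$. Lemma~\ref{lemma:split} and the three properties above
clearly carry over to this notion.

\begin{proposition}\label{prop:complete}
Let $k\geq2$ and $y<\xi_k$. The complete graph $K_k$, with all weights equal to
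$y$, is eventually excluded.
\end{proposition}

\begin{proof}
We may assume that $\xi_{k-1}<y<\xi_k$. Let $\eta_l=H_l(y)/H_{l-1}(y)$. By
Lemma~\ref{lemma:hermite}, the numbers $\eta_1,\dots,\eta_{k-1}$ are positive,
$\eta_k$ is negative, $\eta_1=y$ and $\eta_{l+1}=y-l/\eta_l$. We prove the
following statement by induction on $l\leq k$.
\begin{quote}
$(*_l)$\quad The graph $K_l$ with weights $(s,y,\dots,y)$ is eventually excluded
for every $s<y-\eta_l$.
\end{quote}
Because $\eta_k<0$, the proposition is the case $s=y$ of $(*_k)$.

The statement $(*_1)$ only concerns negative weights, so it is true. Assume
$(*_l)$ for some $l<k$. Consider $K_{l+1}$, in which one vertex $v$ has weight
\[
0\leq s<y-\eta_{l+1}=l/\eta_l
\]
and the others have weight $y$. Apply Lemma~\ref{lemma:split} repeatedly at $v$,
so as to separate its $l$ edges and give weight $s/l$ to each of them. We are
reduced to the graph formed by $K_l$ and by one pendant edge $vj$, in which $v$
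has weight $s/l$.

Choose $y'>\eta_l$ such that $y's/l<1$, and apply Lemma~\ref{lemma:split} at
$j$. The pendant edge forms the first group and receives weight $y'$; the other
edges at $j$ form the second group and receive weight $y-y'$. The first graph
contains an edge with weights $s/l$ and $y'$, which is eventually excluded. The
second graph contains $K_l$ with weights $(y-y',y,\dots,y)$, which is eventually
excluded by $(*_l)$. This proves $(*_{l+1})$.
\end{proof}

\section{The effective cone}\label{sec:cone}

\subsection{Specialization to a nodal curve}
Let $X_0$ be a connected projective nodal curve of arithmetic genus $g\geq2$,
and let $Y_1,\dots,Y_s$ be the components of its normalization.

\begin{lemma}\label{lemma:nodal}
Let $n$ be a positive rational number such that $sn>\nu(g,d)$. Then there exist
an integer $m\geq1$, line bundles $A_\alpha$ of degree $mn$ on the curves
$Y_\alpha$, indices $\alpha_1,\dots,\alpha_d$ and a nonzero section $\sigma$ of
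$A_{\alpha_1}\boxtimes\dots\boxtimes A_{\alpha_d}$ on
$Y_{\alpha_1}\times\dots\times Y_{\alpha_d}$, with the following properties for
all $i\neq j$.
\begin{itemize}
\item[(a)] If $\alpha_i=\alpha_j$, then $\sigma$ vanishes to order at least $m$
along $\{z_i=z_j\}$.
\item[(b)] If $a\in Y_{\alpha_i}$ and $b\in Y_{\alpha_j}$ are the two preimages
of a node, then $\sigma$ has multiplicity at least $m$ along
$\{z_i=a,\ z_j=b\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smoothing $\mathcal X\to\D$ of $X_0$ over a disc with coordinate $t$,
given by $zw=t$ near each node (see \cite[Chapter XI]{ACG}). After shrinking the
disc, the fibres $X_t$ are smooth for $t\neq0$, and there is a section
$\Sigma_\alpha$ through a smooth point of each component of $X_0$. Let
$\mathcal Z$ be the $d$-fold fibre product of $\mathcal X$ over $\D$. When $mn$
is an integer, set
\[
\mathcal L_m=\mathcal O_{\mathcal X}\Big(mn\sum_\alpha\Sigma_\alpha\Big)^{\boxtimes d}.
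\]

For every $t\neq0$, we have $sn>\nu(X_t,d)$ by Lemma~\ref{lemma:general}. So, for
some $m$, the bundle $\mathcal L_m(-m\sum\Delta_{ij})$ has a nonzero section on
$X_t^d$. Fix a value of $m$ that works for uncountably many $t$, and let
$\mathcal I$ be the product of the ideal sheaves of the diagonals of
$\mathcal Z$. By Grauert's theorems, the direct image of
$\mathcal I^m\mathcal L_m$ on $\D$ is coherent and has positive rank. Hence
$\mathcal L_m$ has a nonzero section that vanishes to order $m$ along all the
diagonals over $t\neq0$. Dividing it by a power of $t$, we obtain a section
$\tilde\sigma$ with the same property, whose restriction to $X_0^d$ is nonzero.
As $X_0^d$ is reduced, $\tilde\sigma$ pulls back to a nonzero section $\sigma$ on
some product $Y_{\alpha_1}\times\dots\times Y_{\alpha_d}$.

Near a point all of whose coordinates are smooth points of $X_0$, we can view
$\tilde\sigma$ as a holomorphic function of $(z_1,\dots,z_d,t)$. If the $i$-th
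and $j$-th coordinates of the point agree, this function is divisible by
$(z_i-z_j)^m$ for $t\neq0$, and therefore everywhere. This gives (a).

For (b), take a point whose $i$-th and $j$-th coordinates are at the node, and
whose other coordinates are smooth points. We treat the latter as parameters and
omit them. Locally $\mathcal Z$ is $\{zw=z'w'\}$, and we may suppose that the
product of the branches through $a$ and $b$ is the $(z,w')$-plane $\{w=z'=0\}$.
Extend $\tilde\sigma$ to a convergent power series $\Phi(z,w,z',w')$ and write
\[
\Phi(z,uw',uz,w')=\sum_{k\geq0}\Phi_k(z,w',u),
\]
where $\Phi_k$ is homogeneous of degree $k$ in $(z,w')$. Notice that $\Phi_k$ is
a polynomial of degree at most $k$ in $u$, and that the series converges for
$|u|<2$ and $(z,w')$ small. Where $uzw'\neq0$, the functions $(z,w',u)$ are
coordinates on $\mathcal Z$, in which the diagonal is $\{u=1\}$. So the first $m$
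Taylor coefficients of the left hand side at $u=1$ vanish identically, and every
$\Phi_k$ is divisible by $(u-1)^m$. This forces $\Phi_k=0$ for $k<m$. Setting
$u=0$, we get (b).
\end{proof}

If all the $Y_\alpha$'s are rational, and the preimages of the nodes lie in
$\C\subset\PP^1$, then $\sigma$ is just a polynomial of degree at most $mn$ in
each variable.

\subsection{The case of few points}

\begin{proposition}\label{prop:blocks}
Let $k\geq2$ and $0<y<\xi_k$. There is a constant $h=h(k,y)$ such that
\[
\nu(g,d)\geq y\sqrt{qg}
\]
for every integer $q\geq1$ with $q(k-1)<d$ and $g/q\geq h$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:complete}, there are an integer $r$ and a rational
number $n>y\sqrt{r/2}$ such that $K_k$, with all weights equal to $n$, is
$r$-excluded. Fix also an integer $R\geq2(n+1)^2$. These numbers depend only on
$k$ and $y$.

A \emph{block of size $M$} is a nodal curve built from $M$ copies of $\PP^1$ as
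follows. Any two copies are glued to each other at $r$ pairs of points, and each
copy is glued to itself at $R$ pairs of points. The set of all these points is
chosen to be very general. The arithmetic genus of a block is
\[
h_M=r\binom M2+MR-M+1\sim\frac{rM^2}{2}\qquad\text{as }M\to\infty .
\]
Let $M$ be the largest integer with $h_M\leq g/q$. Because $n>y\sqrt{r/2}$, we
have $Mn\geq y\sqrt{g/q}$ as soon as $g/q$ exceeds a constant $h(k,y)$.

Join $q$ blocks of size $M$ in a chain, and then identify $g-qh_M$ further pairs
of points. The result is a connected nodal curve $X_0$ of arithmetic genus $g$,
with $qM$ rational components. We claim that $qMn\leq\nu(g,d)$, which proves the
proposition.

If not, Lemma~\ref{lemma:nodal} provides a nonzero polynomial $\sigma$ and
components $Y_{\alpha_1},\dots,Y_{\alpha_d}$. Since $d>q(k-1)$, at least $k$ of
the indices $i$ have $Y_{\alpha_i}$ in the same block; say that $i=1,\dots,k$ do.

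Suppose that $\alpha_i=\alpha_j$ for two of these indices, and give general
values to the other $d-2$ variables. By (b), we obtain a nonzero polynomial of
degree at most $mn$ in $z_i$ and in $z_j$, which has order $m$ at the $R$ very
general points given by the self-gluings of $Y_{\alpha_i}$. This contradicts
Lemma~\ref{lemma:edge}.

Hence $\alpha_1,\dots,\alpha_k$ are distinct. Then different edges $ij$ of $K_k$
correspond to different pairs of components, and so the nodes that join
$Y_{\alpha_i}$ to $Y_{\alpha_j}$ define a very general configuration for $K_k$.
Give general values to $z_{k+1},\dots,z_d$. By (b), the resulting nonzero
polynomial has order $m$ along this configuration, against the choice of $r$
and $n$.
\end{proof}

\begin{proof}[Proof of Theorem A]
It is enough to show that $g-c(g,d)\sim\xi_d\sqrt g$ along every sequence of
pairs $(g,d)$ with $g/d\to\infty$, in which $d$ is either constant or tends to
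infinity. Because $\xi_d\geq\sqrt{d-1}$, we have $d-1=o(\xi_d\sqrt g)$ along such
a sequence. So Theorem~B gives
\[
g-c(g,d)\leq(1+o(1))\,\xi_d\sqrt g .
\]
As $g-c(g,d)=\nu(g,d)-(d-1)$, it remains to prove that
$\nu(g,d)\geq(1-o(1))\,\xi_d\sqrt g$.

If $d$ is constant, apply Proposition~\ref{prop:blocks} with $k=d$ and $q=1$,
and let $y$ tend to $\xi_d$.

If $d\to\infty$, fix $k\geq2$ and take $q=\lfloor(d-1)/(k-1)\rfloor$. Then
$g/q\to\infty$, and Proposition~\ref{prop:blocks} gives
\[
\liminf\frac{\nu(g,d)}{\sqrt{gd}}\geq\frac{\xi_k}{\sqrt{k-1}} .
\]
The right hand side tends to $2$ as $k\to\infty$. Since $\xi_d\sim2\sqrt d$, the
proof is complete.
\end{proof}

\subsection{The case of many points}
When $g/d$ is bounded, there is not enough genus to build large blocks. We use
instead $d-1$ copies of a curve that gives the sharp bound for two points, of
the kind considered in \cite{CK}.

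\begin{proof}[Proof of Theorem C]
The last inequality is Theorem~B. The first one holds because
$\lfloor a\rfloor\geq a/2$ for $a\geq1$. For the middle one, set
$e=\lfloor\sqrt{g/(d-1)}\rfloor\geq1$. We must show that
$\nu(g,d)\geq(d-1)(e+1)$.

Take a general pencil of curves of degree $e$ in $\PP^2=\mathrm{Sym}^2\PP^1$. Its
base points are $e^2$ pairs $\{a_l,b_l\}$, and we may assume that the $2e^2$
points $a_l,b_l$ are distinct and lie in $\C$. Pulling back to
$\PP^1\times\PP^1$, we get a pencil of bidegree $(e,e)$ whose base points are
the $(a_l,b_l)$ and the $(b_l,a_l)$. Let $Y$ be the nodal curve obtained from
$\PP^1$ by identifying $a_l$ with $b_l$ for every $l$. Join $d-1$ copies of $Y$
in a chain, and identify $g-(d-1)e^2$ further pairs of points to reach genus
$g$.

Let $n$ be a rational number with $(d-1)n>\nu(g,d)$, and apply
Lemma~\ref{lemma:nodal}. Two of the $d$ indices $\alpha_i$ must coincide. Give
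general values to the other variables and, using (a), divide by $(z_i-z_j)^m$.
We obtain a nonzero polynomial of degree at most $m(n-1)$ in each of $z_i$ and
$z_j$. By (b), it has order $m$ at the $2e^2$ base points. Intersecting with a
general member of the pencil, we find $2e\,m(n-1)\geq2e^2m$, that is
$n\geq e+1$. Letting $n$ decrease to $\nu(g,d)/(d-1)$, we are done.
\end{proof}

\appendix
\section{Hermite and Laguerre polynomials}\label{app}

The first lemma is classical; see \cite[Chapters III and VI]{Sze}.

\begin{lemma}\label{lemma:hermite}
The zeros of $H_k$ are real and simple, and they strictly interlace those of
$H_{k+1}$. In particular, $0=\xi_1<\xi_2<\cdots$, and $H_k$ is negative on
$(\xi_{k-1},\xi_k)$ and positive on $(\xi_k,\infty)$. Moreover,
$\xi_k\geq\sqrt{k-1}$ and $\xi_k\sim2\sqrt k$.
\end{lemma}

The bound $\xi_k\geq\sqrt{k-1}$ holds because the zeros of $H_k$ are symmetric
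about the origin and the sum of their squares is $k(k-1)$.

The next lemma concerns the intersection numbers
\[
P_k(c)=(\theta-cx)^k=\sum_{l=0}^k\binom kl\frac{g!}{(g-l)!}(-c)^{k-l},
\qquad0\leq k\leq g .
\]

\begin{lemma}\label{lemma:laguerre}
For $1\leq k<g$,
\[
P_{k+1}=(g-c-k)P_k-ckP_{k-1}.
\]
For $1\leq k\leq g$, the zeros of $P_k$ are positive and simple, and the smallest
ones satisfy $g=\lambda_{g,1}>\lambda_{g,2}>\dots>\lambda_{g,g}$. In particular,
$P_0,\dots,P_d$ are positive on $[0,\lambda_{g,d})$.
\end{lemma}

\begin{proof}
The number $P_k/k!$ is the coefficient of $t^k$ in $\Psi=(1+t)^ge^{-ct}$. The
recurrence follows from $(1+t)\,\partial_t\Psi=(g-c-ct)\Psi$. The explicit sum
shows that $P_k/k!$ is the Laguerre polynomial of degree $k$ and parameter
$g-k\geq0$, whose zeros are positive and simple \cite[Chapter V]{Sze}. Finally,
$\partial_cP_k=-kP_{k-1}$, so that $\lambda_{g,k}<\lambda_{g,k-1}$ by Rolle's
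theorem, and $P_k(0)>0$.
\end{proof}

\begin{lemma}\label{lemma:zero}
For $2\leq d\leq g$, we have
\begin{itemize}
\item[(a)] $\lambda_{g,d}\geq(\sqrt g-\sqrt{d-1})^2$;
\item[(b)] $\lambda_{g,d}\geq g-\xi_d\sqrt g-(d-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $c>0$ be smaller than the claimed bound. We show that the ratios
$\beta_k=P_k(c)/P_{k-1}(c)$ are positive for $1\leq k\leq d$, which implies
$P_d(c)>0$. We have $\beta_1=g-c$ and, as long as $\beta_1,\dots,\beta_k$ are
positive and $k<d$,
\[
\beta_{k+1}\geq g-c-(d-1)-\frac{ck}{\beta_k}.
\]

In case (a), set $b=\sqrt{c(d-1)}$. The assumption
$\sqrt c+\sqrt{d-1}<\sqrt g$ means that $g-c-(d-1)>2b$. So $\beta_1>b$, and
$\beta_k>b$ implies $\beta_{k+1}>2b-b=b$.

In case (b), set $y=(g-c-d+1)/\sqrt g>\xi_d$. The ratios
$\eta_k=H_k(y)/H_{k-1}(y)$ are positive for $k\leq d$. We have
$\beta_1\geq\sqrt g\,\eta_1$. As $c<g$, the inequality
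$\beta_k\geq\sqrt g\,\eta_k$ implies
$\beta_{k+1}\geq\sqrt g\,(y-k/\eta_k)=\sqrt g\,\eta_{k+1}$.
\end{proof}

\end{document}
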